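# Product expansion of algebraic codes in every dimension: coprime subgroups and fixed alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bafna and Vyas that Reed–Solomon codes on multiplicative subgroups of pairwise coprime orders in a prime field are product-expanding, in every dimension and at every rate below one. The same proof gives explicit two-sided product-expanding codes over every fixed finite field, including $\mathbb F_2$, in every dimension. We also show that all Reed–Solomon and algebraic-geometry codes of small relative degree and genus are product-expanding, whatever their evaluation sets.

## 1. Introduction

Let $C_i\subseteq\mathbb F^{S_i}$, $i\in[t]$, be linear codes. Put $n_i=|S_i|$ and $S=\prod_iS_i$. Let $C^{(i)}$ be the space of arrays on $S$ whose direction-$i$ lines all lie in $C_i$, and put $\boxplus_iC_i=\sum_iC^{(i)}$. Write $\|c\|$ for the fraction of nonzero entries of an array, and $\|c\|_i$ for its fraction of nonzero direction-$i$ lines.

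A *$C$-decomposition* of $c$ is an expression $c=\sum_ia_i$ with $a_i\in C^{(i)}$. Its *cost* is $\sum_i\|a_i\|_i$. The tuple is *$\rho$-product-expanding* if every $c\in\boxplus_iC_i$ has a decomposition of cost at most $\|c\|/\rho$ [KP22]. For $t=1$ this means relative distance at least $\rho$.

This property underlies the constructions of good locally testable and quantum codes. Quantum applications usually need it to be *two-sided*, meaning that it holds for the dual codes as well.

### Previous results

For $t=2$, product expansion is known for:

- Reed–Solomon (RS) codes with sum of rates bounded below one [PS];
- constant-rate algebraic-geometry (AG) codes, by Garg and Sengupta [GSe];
- random codes over a fixed field [KP22, DHLV];
- high-rate RS codes on subgroups of $\mathbb F_p^*$ of coprime orders, by Bafna and Vyas [BV].

Bafna and Vyas conjectured that the last result holds in every dimension [BV, Conjecture 4.2]. We follow the accounts of this conjecture in [BLN, TZ]. Their private PCPs and their quantum codes with transversal CCZ gates are conditional on it.

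For $t\ge3$, the known two-sided results need fields that grow with the length. They cover random codes [KP25, CRS], randomly punctured RS codes [LLL], and RS codes on certain norm-one groups in characteristic two [GJ, CHLT].

Over a fixed field, locally testable codes are product-expanding, but their duals have bounded distance [KP25]. Ding and Hsieh [DH] proved one-sided expansion for certain triples of low-rate AG codes over a fixed field. They left open two-sided expansion, mixed tuples of codes and duals, and four or more directions.

### New results

An AG code $C(S_i,G_i)$ is the evaluation of a Riemann–Roch space $L(G_i)$ on a finite set $S_i$ of points outside the support of $G_i$. The underlying curve $X_i$ is smooth, projective and geometrically irreducible, of genus $g_i$. RS codes are the case $X_i=\mathbb P^1$.

**Theorem A (the Bafna–Vyas conjecture).** For all $t\ge1$ and $\eta\in(0,1)$ there is $\rho>0$ with the following property. Let $p$ be any prime, and let $S_1,\dots,S_t$ be subgroups of $\mathbb F_p^*$ of pairwise coprime orders $n_i$. Then any RS codes on the $S_i$ of dimensions at most $(1-\eta)n_i$ are $\rho$-product-expanding.

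**Theorem B (AG codes at all rates).** For all $t\ge1$, $\eta\in(0,1)$ and $K\ge1$ there are $\delta,\rho>0$ with the following property. Let $q_1,\dots,q_t$ be distinct powers of a prime $p$, with all $q_i/q_j\le K$. Let $X_i$ be defined over $\mathbb F_{q_i}$, with $S_i\subseteq X_i(\mathbb F_{q_i})$ and $g_i\le\delta n_i$. Then any codes $C(S_i,G_i)$ with $\deg G_i\le(1-\eta)n_i$ are $\rho$-product-expanding over every subfield of $\overline{\mathbb F}_p$ over which they are all defined.

**Theorem C (two-sided expansion over any fixed field).** Fix $\mathbb F_q$, $t\ge1$ and $\eta\in(0,1/2)$. There are $\rho>0$ and an integer $m\ge1$ with the following property. For every large multiple $n$ of $m$ and all integers $k_i\in[\eta n,(1-\eta)n]$, one can construct $[n,k_i]$ codes $C_1,\dots,C_t$ over $\mathbb F_q$, in time polynomial in $n$, such that every tuple with $i$-th entry $C_i$ or $C_i^\perp$ is $\rho$-product-expanding. The same holds for all subtuples.

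**Theorem D (arbitrary evaluation sets).** For every $t$ there are $\delta,\rho>0$ such that any $t$ AG codes over a finite field satisfying
$$\max\{\deg G_i,\ g_i,\ \log(2\max_jn_j)\}\le\delta n_i\qquad(i\in[t])$$
are $\rho$-product-expanding.

For equal lengths the logarithmic condition can be dropped, since every tuple of length $n$ is $(tn^t)^{-1}$-product-expanding. Some bound on the rate is necessary in Theorem D: three RS codes of rate $1/3$ can fail to expand [Kal].

Our constants are small. For $t=3$, the rate threshold of [DH] for their particular curves is much better than that of Theorem D. We do not treat random codes over a fixed field.

The genus-zero case of Theorem B overlaps with [GJ, CHLT]. It also implies Assumption 1.1 of Tan and Zhu [TZ], which concerns subfields $\mathbb F_{P^{m_i}}$ with pairwise coprime $m_i$: take $q_i=P^{a+i}$ with $m_i\mid a+i$. They have announced a proof of that assumption, and we claim no priority for it.

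### Method

Li, Xing, Yuan and Zhu [LXYZ], building on [BCHKS], prove correlated agreement for AG codes without the Polishchuk–Spielman divisibility lemma. They choose an auxiliary divisor over an extension field. They then interpolate one error locator for a whole family of words, with low degree in the parameter, and count incidences.

We apply this strategy to product expansion. The slices $c(\cdot,z)$ of an array $c\in\boxplus_iC_i$ form a family whose syndromes, with respect to $\boxplus_{i<t}C_i$, vary algebraically with $z\in S_t$. We need a small common support for these syndromes, which is a correlated agreement statement.

Section 3 builds the required simultaneous locators, assuming that sparse sets can be interpolated in low degree. Section 4 counts incidences to show that interpolation can fail only because of a curve of small genus with many grid points. That such curves are the obstruction is already the guiding idea in two dimensions [BV, BLN]. Section 5 rules these curves out. The idea of using distinct fields of comparable size comes from [GJ, CHLT, BLN].

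## 2. Conventions and linear algebra

We work over $\Bbbk=\overline{\mathbb F}_p$, which suffices by Lemma 1(a). Choose auxiliary points $\infty_i\in X_i(\Bbbk)\setminus S_i$.

A space of functions *interpolates* a finite set $M$ if it restricts onto $\Bbbk^M$. By Riemann–Roch, $L(a\infty_i)$ interpolates every subset of $S_i$ of size at most $a+1-2g_i$.

For $P\subseteq[t]$, put
$$S_P=\prod_{i\in P}S_i,\qquad B_P(\alpha)=\bigotimes_{i\in P}L(\lfloor\alpha n_i\rfloor\infty_i).$$
A set $M\subseteq S_P$ is:

- *$\alpha$-interpolable* if $B_P(\alpha)$ interpolates it;
- *$\varepsilon$-sparse in direction $i$* if every direction-$i$ line contains at most $\varepsilon n_i$ of its points;
- *$\varepsilon$-sparse* if this holds for all $i\in P$.

The grid has *property $I(\alpha,\varepsilon)$* if, for every nonempty $P$, every $\varepsilon$-sparse subset of $S_P$ is $\alpha$-interpolable. For a subset $T$ of a grid, we identify $\Bbbk^T$ with the arrays supported on $T$.

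**Lemma 1.**

(a) If codes over $\mathbb F\subseteq\Bbbk$ are $\rho$-product-expanding over $\Bbbk$, they are so over $\mathbb F$.

(b) Suppose each $C_i$ is a direct sum along a partition of $S_i$ into parts of size at least $\tau n_i$. If every tuple of summands is $\rho$-product-expanding, then $(C_i)$ is $\tau\rho$-product-expanding.

(c) Let each $\Lambda_i$ be invertible and block diagonal, with blocks of size at most $m$. If $(C_i)$ is $\rho$-product-expanding, then $(\Lambda_iC_i)$ is $m^{-2t}\rho$-product-expanding.

*Proof.* (a) Apply an $\mathbb F$-linear retraction $\Bbbk\to\mathbb F$ to every entry of a decomposition.

(b) Decompose separately on each product of parts. Each line used lies in a full line that is at most $1/\tau$ times as long.

(c) The map $\bigotimes_i\Lambda_i$ and its inverse multiply the number of nonzero entries, and the number of nonzero lines in each direction, by at most $m^t$. ∎

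The next two lemmas extend the subcode lemma of [KP25].

**Lemma 2.** Let $t\ge2$, $C_i\subseteq C_i'$, $c\in\boxplus_iC_i$ and $j\in[t]$. Suppose $(C_i')_{i\ne j}$ is $\rho$-product-expanding. Let $T\subseteq S_{[t]\setminus j}$ have density $\mu$, and suppose every slice $c|_{x_j=z}$ lies in $\Bbbk^T+\boxplus_{i\ne j}C_i'$. Then $c$ has a $C'$-decomposition with $a_j\in C^{(j)}$ and cost at most $\mu+(\|c\|+\mu)/\rho$.

*Proof.* Put $V=\boxplus_{i\ne j}C_i'$. Choose $V_0\subseteq\Bbbk^T$ with $V\oplus V_0=V+\Bbbk^T$, and a projection onto $V_0$ that kills $V$. Apply this projection to every slice of $c$, and call the result $a_j$.

This operation kills $C^{(i)}$ for $i\ne j$ and preserves $C^{(j)}$. Hence $a_j\in C^{(j)}$ and $\|a_j\|_j\le\mu$. All slices of $c-a_j$ lie in $V$, and $\|c-a_j\|\le\|c\|+\mu$. Decompose these slices separately. ∎

**Lemma 3.** For all $t$ and $\rho>0$ there is $\rho'>0$ with the following property. Let $C_i\subseteq C_i'$, and suppose all proper subtuples of $(C_i')$ are $\rho$-product-expanding. If $c\in\boxplus_iC_i$ has a $C'$-decomposition of cost at most $\|c\|/\rho$, then it has a $C$-decomposition of cost at most $\|c\|/\rho'$.

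In particular, if $(C_i')$ is itself $\rho$-product-expanding as well, then $(C_i)$ is $\rho'$-product-expanding.

*Proof.* The case $t=1$ is trivial. By induction, any $t-1$ of the directions, with either $C_i$ or $C_i'$ in each, form a $\rho_1$-product-expanding tuple, where $\rho_1=\rho_1(t,\rho)$.

Suppose $c$ has a decomposition of cost $\kappa$ for $(C_1,\dots,C_{j-1},C_j',\dots,C_t')$. Let $T$ index the nonzero lines of its $j$-th term. Lemma 2 gives a decomposition for $(C_1,\dots,C_j,C_{j+1}',\dots,C_t')$ of cost at most $\kappa+(\|c\|+\kappa)/\rho_1$. Do this for $j=1,\dots,t$. ∎

## 3. From interpolation to product expansion

**Lemma 4.** Let $0<\varepsilon\le1$, and let $M\subseteq S$ be $\varepsilon^t$-sparse in direction $t$. Then $M$ is covered by at most $t!$ cylinders $Z_\nu\times S_{[t]\setminus P_\nu}$, where $t\in P_\nu$ and $Z_\nu\subseteq S_{P_\nu}$ is $\varepsilon$-sparse.

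*Proof.* The case $t=1$ is trivial. For $i<t$, let $M^i\subseteq S_{[t]\setminus i}$ index the direction-$i$ lines containing more than $\varepsilon n_i$ points of $M$. The points of $M$ on none of these lines form an $\varepsilon$-sparse set.

A plane in directions $i,t$ contains at most $\varepsilon^tn_in_t$ points of $M$. So $M^i$ is $\varepsilon^{t-1}$-sparse in direction $t$, and we cover it by induction. This uses at most $1+(t-1)(t-1)!\le t!$ cylinders. ∎

**Lemma 5 (common support).** Let $t\ge2$, $C_i=C(S_i,G_i)$, $c\in\boxplus_iC_i$ and $T\subseteq S_{[t-1]}$. Suppose $M=\operatorname{supp}(c)\setminus(T\times S_t)$ is covered by at most $t!$ cylinders $Z_\nu\times S_{[t]\setminus P_\nu}$ with $t\in P_\nu$. Let $w_i\ge0$ be integers such that $\bigotimes_{i\in P_\nu}L(w_i\infty_i)$ interpolates $Z_\nu$ for each $\nu$. Put
$$G_i'=G_i+2\,t!\,w_i\infty_i,\qquad C_i'=C(S_i,G_i').$$
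If $w_t\ge2g_t+1$ and $\deg G_t'\le n_t-2$, then
$$c(\cdot,z)\in\Bbbk^T+\boxplus_{i<t}C_i'\qquad\text{for all }z\in S_t.\tag{1}$$

*Proof.* Fix $z$. The space $L(w_t\infty_t)$ interpolates any two points and $\Bbbk$ is infinite. So it contains a function $\pi$ whose only zero in $S_t$ is $z$.

Choose $f_\nu\in\bigotimes_{i\in P_\nu}L(w_i\infty_i)$ equal to $1/\pi(x_t)$ at all $x\in Z_\nu$ with $x_t\ne z$. The locator
$$E=\prod_\nu(1-\pi f_\nu)$$
equals $1$ on the slice $x_t=z$ and vanishes on the rest of $M$. Its pole orders give $Ec\in\boxplus_iC_i'$.

The code $C_t'$ has no word of weight one. So some linear functional kills $C_t'$ and takes the value $1$ on the unit vector at $z$. Apply it to every direction-$t$ line of $Ec$. The result lies in $\boxplus_{i<t}C_i'$ and equals $c(y,z)$ at every $y\notin T$. ∎

**Proposition 6.** Let $\eta\in(0,1)$, $\alpha=\eta/(2^{t+1}t!)$ and $0<\varepsilon\le\alpha/3$. Suppose the grid has property $I(\alpha,\varepsilon)$ and $g_i\le\varepsilon n_i$ for all $i$. Then any codes $C(S_i,G_i)$ with $\deg G_i\le(1-\eta)n_i$ are $\rho$-product-expanding, where $\rho=\rho(t,\eta,\varepsilon)>0$.

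*Proof.* For $t=1$ this is the designed distance bound. Let $t\ge2$ and $c\in\boxplus_iC_i$. Let $T$ index the direction-$t$ lines with more than $\varepsilon^tn_t$ nonzero entries. Its density is at most $\|c\|/\varepsilon^t$. Define $M$ and $C_i'$ as in Lemma 5, with $w_i=\lfloor\alpha n_i\rfloor$. Then $\deg G_i'\le(1-\eta/2)n_i$.

If $M$ is empty, (1) is trivial. Otherwise $\varepsilon n_t\ge1$, so $w_t\ge2g_t+1$ and $\deg G_t'\le n_t-2$. Lemmas 4 and 5 then give (1).

The induction hypothesis, with $\eta/2$ in place of $\eta$, applies to all proper subtuples of $(C_i')$, because the corresponding value of $\alpha$ does not decrease. Lemmas 2 and 3 now give a $C$-decomposition of cost $O_{t,\eta,\varepsilon}(\|c\|)$. ∎

## 4. Failure of interpolation forces a curve

Put $X=\prod_iX_i$. For an irreducible curve $\Gamma\subseteq X$, let $d_i(\Gamma)$ be the degree of its projection to $X_i$, taken to be $0$ if the projection is constant. Define
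$$\deg\Gamma=\sum_in_id_i(\Gamma),$$
and extend this additively to reduced curves.

In the next two lemmas, $H=\boxtimes_i\mathcal O(h_i\infty_i)$ with $h_i\ge4g_i+1$. This line bundle is very ample. We write
$$R_j=H^0(X,H^j)=\bigotimes_iL(jh_i\infty_i).$$
Zeros of elements of $R_j$ are zeros as sections. On $S$ they agree with zeros as functions.

The first lemma uses the Frobenius trace in the manner of [MS].

**Lemma 7.** Let $j\ge1$, let $W$ be the common zero set of a subspace $J\subseteq R_j$, and let $x$ be an isolated point of $W$. For every $j'\ge3tj$, some element of $R_{j'}$ vanishes on $W\setminus\{x\}$ but not at $x$.

*Proof.* Let $\mathfrak a$ be the ideal sheaf generated by $J$, and let $b:\widetilde X\to X$ be its blow-up. A basis of $J$ embeds $\widetilde X$ in some $X\times\mathbb P^r$, with $\mathcal O_{\mathbb P^r}(1)$ restricting to $\mathcal O_{\widetilde X}(1)\otimes b^*H^j$. Hence $\mathcal O_{\widetilde X}(1)\otimes b^*H^{j+1}$ is ample.

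For large $N$ we have $b_*\mathcal O_{\widetilde X}(N)=\mathfrak a^N$. Serre vanishing and the Leray injection on $H^1$ therefore give
$$H^1(X,\mathfrak a^N\otimes\omega_X\otimes H^{(j+1)N})=0\qquad(N\gg0).\tag{2}$$

Take $N=tQ$, with $Q=p^e$ large, and put $A=H^{t(j+1)}$. Since $X$ is smooth, the trace of Frobenius [BK, §1.3] gives a surjection of sheaves
$$\operatorname{Tr}:F^e_*(\omega_X\otimes A^Q)\longrightarrow\omega_X\otimes A,\qquad \operatorname{Tr}(f^Qs)=f\operatorname{Tr}(s).$$
If $u_1,\dots,u_t$ are local coordinates at $y\in W$, then $\mathfrak a_y^{tQ}\subseteq(u_1^Q,\dots,u_t^Q)$. So the trace of any germ at $y$ of $\mathfrak a^{tQ}\otimes\omega_X\otimes A^Q$ vanishes at $y$.

Choose a germ $s_0$ at $x$ whose trace is nonzero at $x$. The point $x$ supports a connected component of the scheme defined by $\mathfrak a^{tQ}$. By (2), there is a global section $s$ of $\omega_X\otimes A^Q$ that equals $s_0$ on this component and $0$ on the others. Then $\operatorname{Tr}(s)$ vanishes on $W\setminus\{x\}$ but not at $x$.

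Finally, $H^{j'}\otimes(\omega_X\otimes A)^{-1}$ is a box product of line bundles of degree at least $2g_i$, so it is globally generated. Multiply $\operatorname{Tr}(s)$ by one of its sections that is nonzero at $x$. ∎

The second lemma is Castelnuovo's argument.

**Lemma 8.** Let $W$ be the common zero set of $J\subseteq R_m$, where $m\ge1$. Let $\Gamma$ be a reduced union of one-dimensional irreducible components of $W$. Put $d=H\cdot\Gamma$ and $j_0=3tm$. Then
$$\dim R_j|_\Gamma\ge(j-j_0)d\quad(j\ge j_0),\qquad-\chi(\mathcal O_\Gamma)\le j_0d.$$

*Proof.* A general $\lambda\in R_1$ vanishes at exactly $d$ distinct points of $\Gamma$, each lying on only one component of $W$. These points are isolated in the zero set of $J+\lambda R_{m-1}$. By Lemma 7, evaluation at them maps $R_j|_\Gamma$ onto $\Bbbk^d$ for $j\ge j_0$.

The kernel contains $\lambda R_{j-1}|_\Gamma\cong R_{j-1}|_\Gamma$. So the dimension grows by at least $d$ at each step, which proves the first bound. The second follows because $h^0(\Gamma,H^j)=jd+\chi(\mathcal O_\Gamma)$ for large $j$. ∎

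**Proposition 9.** Let $t\ge2$, $\alpha,\xi\in(0,1)$ and $\gamma=\alpha/(24t)$. There is $\beta=\beta(t,\alpha,\xi)\in(0,\alpha]$ with the following property. Assume $\beta n_i\ge4g_i+2$ for all $i$. Suppose $M\subseteq S$ is not $\alpha$-interpolable, but every slice $M_z=\{y:(y,z)\in M\}$, $z\in S_t$, is $\beta$-interpolable.

Then there are an irreducible curve $\Gamma\subseteq X$ and a set $M_0\subseteq M\cap\Gamma$ such that:

(i) $|M_0|\ge\gamma\deg\Gamma$;

(ii) the geometric genus of $\Gamma$ is at most $1+\xi\deg\Gamma$;

(iii) every irreducible curve $\Gamma'\ne\Gamma$ containing $M_0$ satisfies $|M_0|\le2+\xi(\deg\Gamma+\deg\Gamma')$.

*Proof.* For an integer $N$, put
$$\beta=\frac4{N^2},\qquad m=2N,\qquad j_0=3tm,\qquad\ell=\Big\lfloor\frac{\alpha}{3t\beta}\Big\rfloor.$$
Take $N$ large enough that
$$j_0\beta\le\xi,\qquad(\ell-j_0)\beta\ge\frac{\alpha}{6t}.\tag{3}$$
Define $H$ by $h_i=\lfloor\beta n_i\rfloor\ge\beta n_i/2$. Then $R_{3t\ell}\subseteq B_{[t]}(\alpha)$, and every curve satisfies
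$$\tfrac\beta2\deg\Gamma\le H\cdot\Gamma\le\beta\deg\Gamma.$$

Replace $M$ by a minimal subset that is not $\alpha$-interpolable. Let $J_j\subseteq R_j$ be the space of locators of $M$, that is, sections vanishing on $M$. It has codimension at most $|M|$. Let $W_j$ be its common zero set. Since $J_mR_{\ell-m}\subseteq J_\ell$, we have $M\subseteq W_\ell\subseteq W_m$.

*Step 1: no point of $M$ is isolated in $W_\ell$.* If $x\in M$ were isolated, Lemma 7 would give a function in $B_{[t]}(\alpha)$ vanishing on $M\setminus\{x\}$ but not at $x$. By minimality $M\setminus\{x\}$ is $\alpha$-interpolable, so $M$ would be too.

*Step 2: at least half of the points of $M$ are isolated in their fibre of $W_m\to X_t$.* Call such points *good*. Let $R_j'$ be the analogue of $R_j$ for the first $t-1$ factors. For $z\in S_t$, let $J(z)\subseteq R_m'$ be the specialization of $J_m$ at $x_t=z$, and let $\kappa_z$ be its codimension.

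We first bound $\sum_z\kappa_z$ from above. Let $Y\subseteq S_t$ have size $Nh_t$, which is at most $n_t$ by (3). The space $L(mh_t\infty_t)$ interpolates $Y$. So $R_m/J_m$ surjects onto $\bigoplus_{z\in Y}R_m'/J(z)$, and $\sum_{z\in Y}\kappa_z\le|M|$. Averaging over $Y$ gives
$$\sum_{z\in S_t}\kappa_z\le\frac{n_t|M|}{Nh_t}\le\frac{N|M|}2.\tag{4}$$

We next bound $\kappa_z$ from below. For $y\in M_z$, the hypothesis on slices gives $e_y\in R_1'$ equal to $1$ at $y$ and $0$ on the rest of $M_z$. The space $R_1'$ contains $1$ and local coordinates at $y$. Hence $e_y^NR_N'\subseteq R_m'$ surjects onto $\mathcal O_y/\mathfrak m_y^N$, and it vanishes to order $N$ at the other points of $M_z$. It follows that
$$\kappa_z\ge\sum_{y\in M_z}\dim\mathcal O_y/\big(J(z)\mathcal O_y+\mathfrak m_y^N\big).$$
If $(y,z)$ is not good, the local ring $\mathcal O_y/J(z)\mathcal O_y$ has positive dimension. The powers of its maximal ideal then strictly decrease, so the corresponding term is at least $N$. By (4), at most $|M|/2$ points are not good.

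*Step 3: extracting the curve.* At a good point, $W_m$ has local dimension at most one, because the fibre is cut out locally by one equation. By Step 1, $W_\ell$ has positive local dimension there. So every good point lies on a one-dimensional component of $W_m$ that is contained in $W_\ell$.

Let $\Gamma_*$ be the union of these components. Since $J_\ell$ vanishes on $\Gamma_*$, Lemma 8 and (3) give
$$|M|\ge\dim R_\ell|_{\Gamma_*}\ge(\ell-j_0)\tfrac\beta2\deg\Gamma_*\ge2\gamma\deg\Gamma_*.$$
Hence some component $\Gamma$ contains at least $\gamma\deg\Gamma$ good points. Let $M_0$ be the set of these points. This proves (i).

The geometric genus is at most $1-\chi(\mathcal O_\Gamma)$, so Lemma 8 and (3) give (ii).

For (iii), suppose first that $\Gamma'\not\subseteq W_m$. Some element of $J_m$ is then nonzero on $\Gamma'$, and it vanishes on $M_0$. So $|M_0|\le mH\cdot\Gamma'\le\xi\deg\Gamma'$.

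If instead $\Gamma'\subseteq W_m$, then $\Gamma'$ is a component of $W_m$, because it contains a good point. We have
$$\chi(\mathcal O_{\Gamma\cup\Gamma'})=\chi(\mathcal O_\Gamma)+\chi(\mathcal O_{\Gamma'})-\operatorname{length}(\Gamma\cap\Gamma')\le2-|M_0|.$$
Lemma 8 applied to $\Gamma\cup\Gamma'$ now gives (iii). ∎

## 5. Proofs of Theorems A and B

We use the following published bound.

**Theorem (Corvaja–Zannier [CZ, Theorem 2]).** Let $Y$ be a smooth projective irreducible curve of genus $g$ over $\Bbbk$. Let $u,v\in\Bbbk(Y)^*$ be multiplicatively independent modulo $\Bbbk^*$, with nonzero differentials. Let $\Sigma$ be the set of their zeros and poles, and put $\chi=|\Sigma|+2g-2$. Then
$$\sum_{y\notin\Sigma}\min\{\operatorname{ord}_y(1-u),\operatorname{ord}_y(1-v)\}\le\max\Big\{3\sqrt[3]2\,(\chi\deg u\deg v)^{1/3},\ \frac{12\deg u\deg v}p\Big\}.$$

Fix $K\ge1$. A grid has *type A* if $X_i=\mathbb P^1$ and the $S_i$ are as in Theorem A. It has *type B* if $X_i$ is defined over $\mathbb F_{q_i}$ and $S_i\subseteq X_i(\mathbb F_{q_i})$, with the $q_i$ as in Theorem B. Both types are preserved when factors are omitted.

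**Proposition 10.** For all $t$ and $\alpha\in(0,1)$ there is $\varepsilon=\varepsilon(t,\alpha,K)\in(0,\alpha/3]$ such that every grid of type A or B with all $g_i\le\varepsilon n_i$ has property $I(\alpha,\varepsilon)$.

*Proof.* The assertion remains true when $\varepsilon$ is decreased. For $t=1$, Riemann–Roch gives it with $\varepsilon=\alpha/3$. For $t\ge2$, put
$$\gamma=\frac\alpha{24t},\qquad\xi=\min\Big\{\Big(\frac\gamma7\Big)^3,\frac\gamma{K+4}\Big\},$$
and take $\beta$ from Proposition 9. Choose $\varepsilon\le\min\{\xi,\beta/6,\gamma^2/13\}$ so small that, by induction, the grids on proper subsets of the factors have property $I(\beta,\varepsilon)$.

It remains to treat an $\varepsilon$-sparse set $M\subseteq S$. Suppose it is not $\alpha$-interpolable. It is then nonempty, so $\varepsilon n_i\ge1$ and $\beta n_i\ge4g_i+2$ for all $i$. Proposition 9 gives $\Gamma$ and $M_0$. Write $d_i=d_i(\Gamma)$ and $D=\deg\Gamma\ge1/\varepsilon$. In each case below we contradict $|M_0|\ge\gamma D$.

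*Type B.* If only one $d_i$ is nonzero, then $\Gamma$ is an axis-parallel copy of $X_i$. Sparsity gives $|M_0|\le\varepsilon n_i<\gamma D$.

Otherwise, let $\Phi:X\to X$ act on $X_i$ by its $q_i$-Frobenius morphism. It fixes every point of $S$, so $\Gamma'=\Phi(\Gamma)$ contains $M_0$. If $r$ is the degree of $\Gamma\to\Gamma'$, then
$$r\,d_i(\Gamma')=q_id_i\qquad(i\in[t]).$$
Two of the $d_i$ are nonzero and the $q_i$ are distinct, so $\Gamma'\ne\Gamma$.

Put $q_*=\min_iq_i$. The field $\Phi^*\Bbbk(\Gamma')$ lies in $\Bbbk(\Gamma)^{q_*}$, which has index $q_*$ in $\Bbbk(\Gamma)$. Hence $r\ge q_*$ and $\deg\Gamma'\le KD$. By (iii),
$$|M_0|\le2+\xi(K+1)D\le\xi(K+3)D<\gamma D.$$

*Type A.* By coprimality, $\prod_in_i$ divides $p-1$. Therefore
$$D\le|M|/\gamma\le\varepsilon p/\gamma<p.$$

Suppose first that two coordinates $x_i,x_j$ are multiplicatively independent modulo constants on $\Gamma$. On the normalization of $\Gamma$, take $u=x_i^{n_i}$ and $v=x_j^{n_j}$. They are nonconstant of degree at most $D<p$, so their differentials are nonzero. By (ii),
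$$\chi\le2(d_i+d_j)+2\xi D\le2\varepsilon D+2\xi D\le4\xi D.$$
Every point of $M_0$ has a preimage at which $u=v=1$. The Corvaja–Zannier bound gives
$$|M_0|\le\max\{6\xi^{1/3},\,12\varepsilon/\gamma\}\,D<\gamma D.$$

In the remaining case, the coordinates generate a subgroup of rank one in the torsion-free group $\Bbbk(\Gamma)^*/\Bbbk^*$. So $x_i=\lambda_iw^{e_i}$ for a single function $w$, constants $\lambda_i$ and integers $e_i$. Thus $\Gamma\cap(\Bbbk^*)^t$ is a coset of a one-dimensional subtorus, and $\Gamma\cap S$ is a coset of a subgroup of $S$.

By coprimality, every subgroup of $S$ is a product of subgroups of the $S_i$. Hence $\Gamma\cap S$ is a product set $\prod_jA_j$. Choose $i$ with $d_i>0$. A fibre of $\Gamma\to X_i$ has at most $d_i$ points, so $\prod_{j\ne i}|A_j|\le d_i$. Thus $\Gamma\cap S$ is covered by at most $d_i$ lines in direction $i$. Sparsity gives $|M_0|\le\varepsilon n_id_i<\gamma D$. ∎

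Theorems A and B follow from Propositions 6 and 10 and Lemma 1(a). In Theorem B we take $\delta=\varepsilon$. ∎

## 6. Proof of Theorem C

We use three standard facts.

- For a prime power $s$, level $j$ of the Garcia–Stichtenoth tower over $\mathbb F_{s^2}$ has genus at most $s^j$. It has at least $N_j=(s-1)s^j$ rational points besides its point at infinity [GSt].
- One-point codes on this tower can be constructed in polynomial time [SAKSD].
- The dual of an AG code of length $n'$ with divisor $G$ is an AG code on the same points, with a divisor of degree $n'+2g-2-\deg G$ [Sti, §2.2].

Take $K=q^{2t}$. Choose $\delta\le\eta/8$ so that Theorem B holds with $\eta/4$ in place of $\eta$, for all tuples of at most $t$ codes. Choose $a\ge1$ with $2/(q^a-1)\le\delta$, and put
$$s_i=q^{a+i},\qquad q_i=s_i^2,\qquad m_i=2(a+i),\qquad m=\prod_im_i.$$

**Construction.** Fix $i$ and use the tower over $\mathbb F_{q_i}$. Choose $j$ with $N_j\le n/m_i<s_iN_j$. Write $n/m_i$ as a sum of at most $s_i$ integers $n'\in[N_j/2,N_j]$. For each summand, level $j$ has genus at most $\delta n'$.

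On $n'$ points of that level, take the nested one-point codes of degrees $\lceil\eta n'/2\rceil$ and $\lfloor(1-\eta/4)n'\rfloor$. For large $n$, the smaller code has rate at most $\eta$ and the larger has rate at least $1-\eta$. The dual of the smaller code has a divisor of degree at most $(1-\eta/4)n'$.

Take direct sums over the summands, and expand every symbol in an $\mathbb F_q$-basis of $\mathbb F_{q_i}$. This gives $A_i^-\subseteq A_i^+\subseteq\mathbb F_q^n$. Let $C_i$ be any $k_i$-dimensional space between them. Then $C_i\subseteq A_i^+$ and $C_i^\perp\subseteq(A_i^-)^\perp$. The latter code is the expansion, in the trace-dual basis, of the direct sum of the duals of the smaller codes.

**Product expansion.** Let $A$ be an $\mathbb F_{q_i}$-linear code, and let $\widetilde A$ be its expansion in a basis $(b_l)$. Apply to each block the invertible matrix $(\sigma(b_l))_{\sigma,l}$, where $\sigma$ ranges over $\operatorname{Gal}(\mathbb F_{q_i}/\mathbb F_q)$. This maps $\widetilde A\otimes\Bbbk$ into $\bigoplus_\sigma\sigma(A)\otimes\Bbbk$, and onto it by a dimension count.

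If $A$ is an AG code, then $\sigma(A)$ is an AG code on the conjugate curve over $\mathbb F_{q_i}$, with the same genus and degree. So over $\Bbbk$, up to block-diagonal maps with bounded blocks, both $A_i^+$ and $(A_i^-)^\perp$ are direct sums of codes covered by Theorem B. Each summand has length at least $n/(2s_im_i)$.

By Theorem B and Lemma 1, all tuples and subtuples with $i$-th entry $A_i^+$ or $(A_i^-)^\perp$ are product-expanding, with a constant independent of $n$. Lemma 3 passes this to the subcodes $C_i$ and $C_i^\perp$. ∎

## 7. Proof of Theorem D

An arbitrary grid can have curves with many grid points, such as the diagonal. We recover interpolation by partitioning the grid at random, after the array $c$ is given.

Fix $b_1,\dots,b_t\in(0,1)$ and integers $r_j$ with $r_j\prod_{i<j}b_i\ge2$. Put
$$\varepsilon=\min_ib_i,\qquad\ell_i=\lceil b_in_i\rceil+2g_i,\qquad V_P^e=\bigotimes_{i\in P}L(e\ell_i\infty_i).$$
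Colour the points of each $S_i$ independently and uniformly with $r_i$ colours. A *box* is a product of colour classes.

**Lemma 11.** Let $Z\subseteq S_P$ be $\varepsilon$-sparse, and put $\omega=2(\max_ir_i)\exp(-\varepsilon^2\min_in_i)$. With probability at least $1-|P||Z|\omega$, the space $V_P^{2|P|}$ interpolates the intersection of $Z$ with every box of $S_P$.

*Proof.* We induct on $|P|$, the case $P=\varnothing$ being trivial. Let $j=\max P$ and $b=\prod_{i\in P\setminus j}b_i$. We first show that
$$\dim V_P^1|_N\ge b|N|\qquad\text{for all }N\subseteq Z.\tag{5}$$
For $i\in P\setminus j$, choose a random $Y_i\subseteq S_i$ of size $\lceil b_in_i\rceil$. The space $V_P^1$ interpolates $N\cap(\prod_iY_i\times S_j)$. Indeed, its factors other than $j$ isolate each direction-$j$ line over $\prod_iY_i$, and each such line has at most $b_jn_j$ points of $N$. This intersection has expected size at least $b|N|$, which proves (5).

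Now fix a nonempty $Z'\subseteq Z$. For $U\subseteq S_j$, put $Z'_U=\{x\in Z':x_j\in U\}$. Let $N(U)$ be the set of common zeros in $Z'$ of the functions in $V_P^1$ that vanish on $Z'_U$. By (5), $b|N(U)|\le|Z'_U|$.

If $U$ is the class of a given colour, then $\mathbb E|N(U)|\le|Z'|/(br_j)\le|Z'|/2$. So some $x\in Z'$ satisfies $\Pr[x\notin N(U)]\ge1/2$.

We amplify this probability. If $\mathcal G\subseteq\{0,1\}^n$ has measure at least $1/2$ under a product measure, then
$$\Pr[\operatorname{dist}(U,\mathcal G)\ge s]\le2e^{-s^2/n}.$$
This follows by applying McDiarmid's inequality [McD] to both tails of the Hamming distance to $\mathcal G$. Thus, except with probability $2e^{-\varepsilon^2n_j}$, the class $U$ differs in fewer than $\varepsilon n_j$ elements from some $U_0$ with $x\notin N(U_0)$.

In that event, take a function in $V_P^1$ that vanishes on $Z'_{U_0}$ but not at $x$. Multiply it by an element of $L(\ell_j\infty_j)$ that vanishes on $U\setminus(U_0\cup\{x_j\})$ but not at $x_j$. The product $f_{x,U}\in V_P^2$ is nonzero at $x$ and vanishes at all $x'\in Z'_U$ with $x'_j\ne x_j$.

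Order $Z$ by starting with $Z'=Z$ and repeatedly removing such a point $x$. This order does not depend on the colouring. Except with probability $|Z|\omega$, the functions $f_{x,U}$ exist for all $x\in Z$ and all colour classes $U$.

By induction, except with probability $(|P|-1)|Z|\omega$, the conclusion of the lemma holds for all slices of $Z$ with $x_j$ fixed. Within a box, multiply $f_{x,U}$ by a function in $V_{P\setminus j}^{2|P|-2}$ that separates $x$ from the other points of its slice in that box. The product is nonzero at $x$ and vanishes at all later points of $Z$ in the box. This triangular system gives interpolation. ∎

*Proof of Theorem D.* We prove the theorem over $\Bbbk$ by induction on $t$. For $t=1$, take $\delta=\rho=1/2$. Let $t\ge2$, and let $\delta'\le1/2$ and $\rho'$ work for all shorter tuples. Define successively
$$r_j=\Big\lceil2\big/\prod_{i<j}b_i\Big\rceil,\qquad b_j=\frac{\delta'}{32\,t\,t!\,r_j}.$$
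We take $\delta$ sufficiently small in terms of these constants. The hypotheses force $n_i\ge(\log2)/\delta$, so we may assume $\ell_i\le2b_in_i$.

Given $c\in\boxplus_iC_i$, let $T$ index its direction-$t$ lines with more than $\varepsilon^tn_t$ nonzero entries. Cover $\operatorname{supp}(c)\setminus(T\times S_t)$ by cylinders over sets $Z_\nu$, as in Lemma 4.

Each $Z_\nu$ has size at most $\exp(t\delta\min_in_i)$. By Lemma 11 and a Chernoff bound, for small $\delta$ there is a colouring with two properties:

- the conclusion of Lemma 11 holds for every $Z_\nu$;
- every colour class $U_i\subseteq S_i$ has size at least $n_i/(2r_i)\ge4$.

Put $w_i=2t\ell_i$ and $G_i'=G_i+2\,t!\,w_i\infty_i$. If $\delta\le\delta'/(4r_i)$, then
$$\deg G_i'\le\delta n_i+\frac{\delta'n_i}{4r_i}\le\delta'|U_i|.$$
The genus and the logarithmic term are also at most $\delta'|U_i|$.

Apply Lemma 5 to the restriction of $c$ to each box. Together these applications give (1) for the codes
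$$C_i'=\bigoplus_{U_i}C(U_i,G_i')\supseteq C_i.$$
By induction and Lemma 1(b), the proper subtuples of $(C_i')$ are $\rho'/(2\max_ir_i)$-product-expanding. The density of $T$ is at most $\|c\|/\varepsilon^t$. Lemmas 2 and 3 therefore give a $C$-decomposition of cost $O_t(\|c\|)$. The codes $C_i'$ depend on $c$, but this constant does not. ∎

## References

- [BCHKS] E. Ben-Sasson, D. Carmon, U. Haböck, S. Kopparty, S. Saraf. On proximity gaps for Reed–Solomon codes. 2025.
- [BK] M. Brion, S. Kumar. *Frobenius Splitting Methods in Geometry and Representation Theory.* Birkhäuser, 2005.
- [BLN] M. Bafna, A. Li, Q. T. Nguyen. Good quantum locally testable codes from product expansion. arXiv:2609.26735.
- [BV] M. Bafna, N. Vyas. Private PCPs from product expansion. ECCC TR26-150.
- [CHLT] Y. Chen, M. M.-Y. Huang, Y. Liu, E.-C. Tang. Cubical sheaf complexes with constant expansion with applications to asymptotically good qLTCs. arXiv:2609.28028.
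- [CRS] E. Chattopadhyay, N. Ringach, N. Spooner. Product expansion of random codes via analytic techniques. arXiv:2610.02512.
- [CZ] P. Corvaja, U. Zannier. Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields. *J. Eur. Math. Soc.* 15 (2013), 1927–1942.
- [DH] C. Ding, M.-H. Hsieh. Uniform three-fold product expansion of algebraic-geometry codes over a fixed field. arXiv:2611.08172.
- [DHLV] I. Dinur, M.-H. Hsieh, T.-C. Lin, T. Vidick. Good quantum LDPC codes with linear time decoders. STOC 2023.
- [GJ] W. Gay, F. G. Jeronimo. Asymptotically good quantum locally testable codes. arXiv:2609.20780.
- [GSe] S. Garg, A. K. Sengupta. Robust local testability of tensor products of constant-rate algebraic geometry codes. ECCC TR25-136.
- [GSt] A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. *J. Number Theory* 61 (1996).
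- [Kal] G. Kalachev. High-dimensional expansion of product codes is stronger than robust and agreement testability. 2023.
- [KP22] G. Kalachev, P. Panteleev. Two-sided robustly testable codes. arXiv:2206.09973.
- [KP25] G. Kalachev, P. Panteleev. Maximally extendable product codes are good coboundary expanders. FOCS 2025; arXiv:2501.01411.
- [LLL] Y. Li, Z. Li, Z.-W. Liu. Transversal non-Clifford gates on almost-good quantum LDPC and quantum locally testable codes. arXiv:2604.01874.
- [LXYZ] S. Li, C. Xing, C. Yuan, R. Zhu. On proximity gaps for one-point algebraic geometric codes. arXiv, October 2026.
- [McD] C. McDiarmid. On the method of bounded differences. *Surveys in Combinatorics*, 1989.
- [MS] M. Mustață, K. Schwede. A Frobenius variant of Seshadri constants. *Math. Ann.* 358 (2014).
- [PS] A. Polishchuk, D. Spielman. Nearly-linear size holographic proofs. STOC 1994.
- [SAKSD] K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert–Varshamov bound. *IEEE Trans. Inform. Theory* 47 (2001).
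- [Sti] H. Stichtenoth. *Algebraic Function Fields and Codes*, 2nd ed. Springer, 2009.
- [TZ] S. J. S. Tan, G. Zhu. Addressable transversal CCZ gates on almost good quantum LDPC codes and nearly optimal magic state protocols. arXiv:2611.23762.
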